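\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\alph*)}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Pk}{\mathbb P^k}
\newcommand{\cL}{\mathcal L}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\cU}{\mathcal U}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Makarov and Smirnov's formalism in every dimension]{Thermodynamic formalism of endomorphisms of projective spaces: Makarov and Smirnov's formalism in every dimension}
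\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic endomorphism of $\Pk$. We study the pressure $P(f,-tu)$, $t<0$, for a class of upper semi-continuous potentials $u$ which contains the geometric potential $\log|\Jac f|$. We prove a dichotomy for each $t<0$. Either some equilibrium state is carried by an algebraic exceptional set, or the transfer operator has a spectral gap on a H\"older space, the pressure is real analytic at $t$, and the equilibrium state is unique, expanding and exponentially mixing. For the geometric potential, the second alternative holds at every $t<0$ for all maps outside a proper algebraic subset of the parameter space. No hyperbolicity of $f$ and no bound on $|t|$ is assumed. The main tool is a weighted Schwarz lemma for inverse branches.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The negative spectrum in one and several variables}
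For uniformly hyperbolic systems, the theory of Sinai, Ruelle and Bowen gives a unique equilibrium state and an analytic pressure at every temperature. Makarov and Smirnov \cite{MS00}, building on work of Ruelle \cite{Rue92}, showed that half of this picture survives for every rational map. The pressure of $-t\log|Df|$ is real analytic for $t<0$, unless a periodic orbit in a finite \emph{exceptional} set becomes an equilibrium state. Zhang \cite{Zha15} developed this formalism for interval maps and potentials with logarithmic poles. He also reproved the non-exceptional complex case, and asked for better function spaces for the complex theory. For positive $t$, see \cite{PRL11}.

Much less is known for endomorphisms of $\Pk$ of degree $d$ when $k\ge2$. Urba\'nski and Zdunik \cite{UZ13} proved uniqueness of the equilibrium state for H\"older potentials of small oscillation, and statistical properties were obtained in \cite{SUZ14}. Bianchi and Dinh \cite{BD23,BD24} treated less regular potentials and established a spectral gap, for generic maps and under the condition $\max\phi-\min\phi<\log d$. These measures, like those of Dupont \cite{Dup12}, have entropy larger than $(k-1)\log d$. The proofs use the gap between the topological degree $d^k$ and the growth rate $d^{k-1}$ of hypersurfaces. The geometric potential is unbounded, and its equilibrium states can have arbitrarily small entropy (\S\ref{s:examples}), so this gap is not available. The one-dimensional arguments do not apply either, since a large Jacobian no longer forces expansion.

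Here we prove, in every dimension, that phase transitions at negative $t$ can only be caused by exceptional sets. These are now algebraic sets, possibly of positive dimension.

\subsection{Statement of the results}
Let $k\ge1$, and let $f$ be a holomorphic endomorphism of $\Pk=\Pk(\C)$ of degree $d\ge2$. Fix a homogeneous polynomial lift $F$ of $f$ to $\C^{k+1}$. We write $\Crit(f)$ for the critical set, $\mu_f$ for the measure of maximal entropy, and $J(f)$ for the support of $\mu_f$. Distances and derivatives on $\Pk$ refer to the Fubini--Study metric. The space $C^\theta$ of $\theta$-H\"older functions on $\Pk$ has the norm $\|h\|_\theta=\|h\|_\infty+|h|_\theta$.

For an upper semi-continuous $\phi:\Pk\to[-\infty,\infty)$, put $S_n\phi=\sum_{j<n}\phi\circ f^j$ and
\[
P(f,\phi)=\sup_\nu\Big(h_\nu(f)+\int\phi\,d\nu\Big),\qquad
\cL_\phi h(z)=\sum_{f(y)=z}e^{\phi(y)}h(y).
\]
Preimages are counted with multiplicity. The supremum is over all invariant probability measures on $\Pk$, and a measure attaining it is an \emph{equilibrium state}. We write $P(f|_K,\phi)$ for the supremum over the measures carried by a set $K$, with $\sup\varnothing=-\infty$.

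Let $\cU$ be the class of potentials
\begin{equation}\label{e:U}
u([Z])=\sum_{i=1}^{\ell}b_i\log|q_i(Z)|+a\log\frac{\|Z\|}{\|F(Z)\|},\qquad a=\frac{\sum_i b_i\deg q_i}{d-1},
\end{equation}
where the $q_i$ are non-zero homogeneous polynomials, $b_i>0$, and the \emph{singular set} $\Lambda(u)=\{q_1\cdots q_\ell=0\}$ contains $\Crit(f)$. If $u\in\cU$ and $t<0$, then $-tu\in\cU$. The modulus of the complex Jacobian is
\[
|\Jac f|([Z])=d^{-1}|\det DF(Z)|\,\big(\|Z\|/\|F(Z)\|\big)^{k+1},
\]
so $\log|\Jac f|$ belongs to $\cU$, with singular set $\Crit(f)$.

A non-empty proper algebraic subset $\Sigma$ of $\Pk$ is \emph{$\Lambda(u)$-exceptional} if none of its irreducible components is contained in $\Lambda(u)$, and
\[
f(\Sigma)\subset\Sigma,\qquad f^{-1}(\Sigma)\setminus\Sigma\subset\Lambda(u).
\]
We call $u$ \emph{non-exceptional} if there is no such set. For $k=1$ and $u=\log|Df|$, this is the notion of Makarov and Smirnov.

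\begin{theorem}\label{t:1}
Let $f$ be an endomorphism of $\Pk$ of degree at least two, and let $u\in\cU$ be non-exceptional. Then $t\mapsto P(f,-tu)$ is real analytic on $(-\infty,0)$, and the following hold for every $t<0$.
\begin{enumerate}
\item For all small $\theta>0$, the operator $\cL_{-tu}$ is bounded on $C^\theta$. The number $e^{P(f,-tu)}$ is an algebraically simple eigenvalue, and the rest of the spectrum lies in a disc about $0$ of strictly smaller radius.
\item The potential $-tu$ has a unique equilibrium state $\mu_t$. Its support is $J(f)$, and its entropy and all its Lyapunov exponents are positive. For $\theta$ as in {\upshape(a)} there are $C>0$ and $\tau<1$ such that, for all bounded measurable $\varphi$ and all $\psi\in C^\theta$,
\[
\Big|\int(\varphi\circ f^n)\,\psi\,d\mu_t-\int\varphi\,d\mu_t\int\psi\,d\mu_t\Big|\le C\tau^n\|\varphi\|_\infty\|\psi\|_\theta .
\]
\end{enumerate}
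\end{theorem}

Uniqueness holds among all invariant measures on $\Pk$, including those of saddle type and those outside $J(f)$.

The second result covers every map. Let $\Sigma_{\max}$ be the union of all $\Lambda(u)$-exceptional sets. By Corollary \ref{c:sigma}, it is empty or is itself exceptional.

\begin{theorem}\label{t:2}
Let $f$ be an endomorphism of $\Pk$ of degree at least two, let $u\in\cU$, and let $t<0$. Exactly one of the following holds.
\begin{enumerate}[label={\upshape(\arabic*)}]
\item Some equilibrium state of $-tu$ is carried by $\Sigma_{\max}$.
\item Statements {\upshape(a)} and {\upshape(b)} of Theorem \ref{t:1} hold at $t$, and the pressure function is real analytic near $t$.
\end{enumerate}
The second case occurs if and only if $P(f|_{\Sigma_{\max}},-tu)<P(f,-tu)$.
\end{theorem}

\subsection{Reduction to the geometric potential}
Let $\End_d(\Pk)$ be the variety of endomorphisms of degree $d$. Exceptional sets are rare in it (Proposition \ref{p:generic}), which gives the following.

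\begin{coro}\label{c:generic}
For all $k\ge1$ and $d\ge2$ there is a dense Zariski open subset of $\End_d(\Pk)$ whose elements $f$ have the following property. The function $P(f,-t\log|\Jac f|)$ is real analytic on $(-\infty,0)$, and statements {\upshape(a)} and {\upshape(b)} of Theorem \ref{t:1} hold with $u=\log|\Jac f|$ for every $t<0$.
\end{coro}

For $k=1$, Theorem \ref{t:1} recovers the non-exceptional case of \cite{MS00}, with H\"older spaces in place of Sobolev spaces or $BV_2$. Makarov and Smirnov also describe the pressure when the first alternative of Theorem \ref{t:2} holds. We do not obtain such a description for $k\ge2$; see \S\ref{s:examples}.

\subsection{Strategy of the proof}
Let $\sigma(\zeta,\xi)=|\zeta-\xi|/|1-\bar\zeta\xi|$ be the pseudo-hyperbolic distance on the unit disc $\D$, and let $\Delta(\zeta,r)$ denote its open balls. A \emph{standard disc} is a map $\gamma(\zeta)=Z+\zeta v$ into $\C^{k+1}$ with $\|Z\|=1$ and $\|v\|=1/2$. Suppose that $f^n(y)=[\gamma(\zeta)]$ and $S_nu(y)>-\infty$. Let $\delta(\zeta,y)$ be the largest $r\le1$ for which there is a holomorphic $g:\Delta(\zeta,r)\to\Pk$ with
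\[
g(\zeta)=y,\qquad f^n\circ g=[\gamma],\qquad S_nu\circ g>-\infty .
\]
In sums over preimages we always omit the terms of weight zero.

\begin{theorem}[Key Lemma]\label{t:key}
For each $u\in\cU$ there are $\alpha,C>0$ such that, for every $n\ge1$, every standard disc $\gamma$ and every $\zeta\in\D$,
\[
\sum_{f^n(y)=[\gamma(\zeta)]}e^{S_nu(y)}\,\delta(\zeta,y)^{-\alpha}\le C\max_{\Pk}\cL_u^n1 .
\]
\end{theorem}

Thus the inverse branches which exist only on small discs carry little weight. For the constant weight, statements of this kind go back to Lyubich \cite{Lyu83} and Briend and Duval \cite{BrD01}, and are proved by counting critical values. We use the maximum principle instead, and this is why the size of the potential plays no role.

The Key Lemma replaces Koebe's distortion theorem. It gives a uniform H\"older bound for the normalized iterates of $\cL_u$, and it shows that inverse branches have bounded derivative on average. A typical backward orbit eventually follows a strongly contracting segment of a $\mu_f$-typical orbit, so this average tends to zero. By submultiplicativity it does so exponentially fast, and the spectral gap follows. The passage from boundedness to contraction is modelled on a familiar argument for random matrix products.

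\subsection{Organization}
Section \ref{s:normal} treats exceptional sets, and Section \ref{s:key} proves the Key Lemma. Section \ref{s:tree} computes the pressure from preimages. In Sections \ref{s:conformal} and \ref{s:gap} we construct the conformal measure and prove the spectral gap. The main theorems are deduced in Section \ref{s:main}. Section \ref{s:examples} contains examples and a problem, and the appendix states the spectral theorems that we use.

\section{Normality}\label{s:normal}
We use the following known facts; see \cite{BrD99,BrD01} and \cite[Chapter 1]{DS10} for the first three, and \cite{New89} for the last.
\begin{enumerate}[label={\upshape(F\arabic*)}]
\item The measure $\mu_f$ is mixing, and $f^{-1}(J(f))=J(f)$. Quasi-plurisubharmonic functions are $\mu_f$-integrable, so proper algebraic sets are $\mu_f$-null.
\item There is a proper algebraic set $E_0=f^{-1}(E_0)$ such that $d^{-kn}(f^n)^*\delta_z\to\mu_f$ for every $z\notin E_0$.
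\item The Lyapunov exponents of $\mu_f$ are positive.
\item The function $\nu\mapsto h_\nu(f)$ is upper semi-continuous.
\end{enumerate}
Fix $u\in\cU$, and write $\Lambda=\Lambda(u)$ and $J=J(f)$. By (F1), $P(f,u)$ is finite, and by (F4), equilibrium states exist.

A point $y\in f^{-n}(z)$ is an \emph{admissible} preimage if $y,\dots,f^{n-1}(y)\notin\Lambda$. Let $p_n(z)$ be $d^{-kn}$ times the number of these preimages. The sequence $p_n(z)$ is non-increasing. We call $z$ \emph{normal} if its limit $p_\infty(z)$ is positive; this is a quantitative form of the notion in \cite{Zha15}. Let $E$ be the set of points that are not normal. A set $K$ is \emph{saturated} if $f^{-1}(K)\setminus\Lambda\subset K$.

The next proof adapts the construction of $E_0$ in \cite{BrD01,DS10}.

\begin{prop}\label{p:normal}
The set $E$ is the largest saturated proper algebraic subset of $\Pk$. Every compact saturated set which is not contained in $E$ contains $J$.
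\end{prop}

\begin{proof}
\textbf{1.} Let $X$ be a hypersurface. Choose a line through $z$ which is not contained in $f^n(X)$. Its preimage under $f^n$ is defined by $k-1$ equations of degree $d^n$ and meets $X$ in a finite set. B\'ezout's theorem gives
\begin{equation}\label{e:bezout}
\#\big(f^{-n}(z)\cap X\big)\le d^{(k-1)n}\deg X .
\end{equation}
A point outside $f(\Lambda)$ has $d^k$ distinct preimages, all outside $\Lambda$. Applying \eqref{e:bezout} to $X=f(\Lambda)$, we get $p_n-p_{n+1}\le d^{-n}d^{k-1}\deg\Lambda$. Hence, for any $c\ge2d^{k-1}\deg\Lambda$,
\begin{equation}\label{e:E}
E=\bigcap_{n\ge1}\{p_n\le c\,d^{-n}\}.
\end{equation}
The function $p_n$ is constructible. It is also lower semi-continuous, because $f^n$ is a local biholomorphism at admissible preimages. So each set on the right is constructible and closed, and therefore algebraic. Thus $E$ is algebraic. It is proper because $p_\infty=1$ outside $\bigcup_{j\ge1}f^j(\Lambda)$. It is saturated because
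\[
p_\infty(z)=d^{-k}\sum_{y\in f^{-1}(z)\setminus\Lambda}p_\infty(y).
\]
If $z$ lies in a saturated proper algebraic set, then all its admissible preimages lie in one hypersurface, and \eqref{e:bezout} shows that $z\in E$. In particular $E_0\subset E$.

\textbf{2.} Let $K$ be compact and saturated, and let $z\in K\setminus E$. By (F2), $\mu_f(K)\ge p_\infty(z)>0$. Since $f^{-1}(K)\subset K\cup\Lambda$ and $\mu_f(\Lambda)=0$, ergodicity gives $\mu_f(K)=1$.
\end{proof}

\begin{coro}\label{c:sigma}
The set $\Sigma_{\max}$ is contained in $E$, and it is empty or exceptional. It carries every invariant probability measure $\nu$ with $\nu(E)=1$ and $\int u\,d\nu>-\infty$.
\end{coro}

\begin{proof}
Let $A$ be the set of points whose whole forward orbit lies in $E\setminus\Lambda$, and let $\overline A$ be its Zariski closure. A measure $\nu$ as in the statement has $\nu(A)=1$. We have $f(A)\subset A$ and $f^{-1}(A)\subset A\cup\Lambda$. Both inclusions pass to $\overline A$, since $f$ is continuous and open in the Zariski topology. No component of $\overline A$ lies in $\Lambda$. So $\overline A$ is empty or exceptional.

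It remains to show that $\overline A$ contains every exceptional set $\Sigma$. By Proposition \ref{p:normal}, $\Sigma\subset E$. Let $X$ be a component of $\Sigma$. Near a general point of $X$, the map $f$ is a local biholomorphism and $f^{-1}(\Sigma)$ coincides with $X$. Hence $f(X)$ is again a component of $\Sigma$. So no $f^j(X)$ lies in $\Lambda$, and $A\cap X$ is dense in $X$ by Baire's theorem.
\end{proof}

\begin{prop}\label{p:generic}
The maps $f$ for which $\log|\Jac f|$ is exceptional lie in a proper algebraic subset of $\End_d(\Pk)$.
\end{prop}

\begin{proof}
Write $E_f$ for the set $E$ associated with $\Lambda=\Crit(f)$. In \eqref{e:E} we may take $c$ independent of $f$, and $p_n$ is constructible and lower semi-continuous in the pair $(f,z)$. Therefore
\[
\mathcal X=\{(f,z): f^j(z)\in E_f\text{ for all }j\ge0\}
\]
is Zariski closed. Its projection to $\End_d(\Pk)$ is Zariski closed and contains the maps in the statement. Suppose that this projection is onto.

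We use two results of Fakhruddin. First, a periodic subvariety of an endomorphism contains periodic points \cite[Theorem 5.1]{Fak03}. Second, the monodromy acts transitively on the points of exact period $b$ of the generic endomorphism \cite[Proposition 3.3]{Fak14}. Equivalently, the variety $\Per_b$ of pairs $(f,z)$ with $z$ of exact period $b$ has only one component $Y_b$ which dominates $\End_d(\Pk)$.

Each fibre of $\mathcal X$ is a non-empty forward invariant algebraic set, so it contains a periodic point. By Baire's theorem, some $\mathcal X\cap\Per_b$ dominates $\End_d(\Pk)$. As $\Per_b$ has finite fibres, $Y_b\subset\mathcal X$. Now take $f=[Z_0^d:\dots:Z_k^d]$ and a point $z$ of exact period $b$ with non-zero coordinates. It is repelling, so it persists under perturbation and $(f,z)\in Y_b$. But $z$ is not postcritical, so $z\notin E_f$. This is a contradiction.
\end{proof}

\section{Inverse branches and proof of the Key Lemma}\label{s:key}
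Put $\cL=\cL_u$ and $M_n=\max\cL^n1$. The operator $\cL$ preserves continuous functions, since $e^u$ is continuous and $f$ is a branched covering. Constants denoted $C$ do not depend on $n$, while $c_n$ and $C_n$ may.

\subsection{Lifts}
Following Ueda \cite{Ued98}, we lift inverse branches to $\C^{k+1}$, where they are uniformly bounded. Since $\|F(Y)\|$ is comparable to $\|Y\|^d$, there is $R\ge2$ such that $\Omega=\{R^{-1}\le\|Y\|\le R\}$ satisfies $F^{-1}(\Omega)\subset\Omega$. Standard discs map $\overline\D$ into $\Omega$.

With the notation of \eqref{e:U}, put $W=d^{-1}\prod_i|q_i|^{b_i}$ and $W_n=\prod_{j<n}W\circ F^j$. Then
\begin{equation}\label{e:weight}
e^{S_nu([Y])}=d^nW_n(Y)\,\|Y\|^a/\|F^n(Y)\|^a .
\end{equation}
Each $y\in f^{-n}([Z])$ has exactly $d^n$ lifts $Y$ with $F^n(Y)=Z$. So
\begin{equation}\label{e:lift}
\|Z\|^a\,\cL^nh([Z])=\sum_{F^n(Y)=Z}W_n(Y)\,\|Y\|^ah([Y]),
\end{equation}
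and in particular
\begin{equation}\label{e:total}
\sum_{F^n(Y)=Z}W_n(Y)\le CM_n\qquad(Z\in\Omega).
\end{equation}
Put $Q=q_1\cdots q_\ell\det DF$ and $Q_n=\prod_{j<n}Q\circ F^j$. Since $\Crit(f)\subset\Lambda$, the polynomial $Q$ has the same zeros as $W$ and divides a power of $q_1\cdots q_\ell$. We can therefore fix $0<\alpha<\min\{1,a\}$ such that
\begin{equation}\label{e:alpha}
W=|Q|^{2\alpha}\,W',
\end{equation}
where $W'$ is a product of non-negative powers of moduli of polynomials.

\subsection{Proof of the Key Lemma}
Fix $n$ and $\gamma$, and let
\[
\Gamma=\{(\zeta,Y)\in\D\times\C^{k+1}:F^n(Y)=\gamma(\zeta),\ Q_n(Y)\ne0\}.
\]
The projection $\Gamma\to\D$ is a local biholomorphism. A \emph{branch} is a holomorphic map from an open subset of $\D$ to $\C^{k+1}$ whose graph lies in $\Gamma$. Two branches on a connected set which agree at one point are equal. Over a disc, the maps in the definition of $\delta$ lift to branches. So $\delta(\zeta,Y):=\delta(\zeta,[Y])$ is the largest $r\le1$ such that there is a branch on $\Delta(\zeta,r)$ with value $Y$ at $\zeta$. By \eqref{e:weight} and \eqref{e:total}, it suffices to prove that
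\begin{equation}\label{e:schwarz}
\Phi(\zeta):=\sum_{Y:\,(\zeta,Y)\in\Gamma}W_n(Y)\,\delta(\zeta,Y)^{-\alpha}\le\max_{|\xi|=1}\sum_{F^n(Y)=\gamma(\xi)}W_n(Y).
\end{equation}

\textbf{1.} \emph{$\Phi$ is bounded, by a constant which may depend on $n$.} Let $(\zeta,Y)\in\Gamma$ and $q=|Q_n(Y)|$. Since $\det DF^n$ divides $Q_n$, we have $\|DF^n(Y)^{-1}\|\le C_n/q$. On a ball of radius $c_nq$ about $Y$, the polynomial $Q_n$ does not vanish and $DF^n(Y)^{-1}DF^n$ is within $1/2$ of the identity. Hence $F^n$ maps this ball injectively onto a set containing a ball of radius $c_n'q^2$ about $\gamma(\zeta)$. It follows that $\delta(\zeta,Y)\ge c_n''q^2$. By \eqref{e:alpha}, $W_n(Y)\le C_nq^{2\alpha}$, so each term of $\Phi$ is bounded.

\textbf{2.} \emph{Each term of $\Phi$ is subharmonic.} This is the classical argument of Hartogs for the distance to the boundary. Let $(\zeta_0,Y_0)\in\Gamma$, put $\delta_0=\delta(\zeta_0,Y_0)$, and let $g$ be the corresponding branch on $\Delta_0=\Delta(\zeta_0,\delta_0)$. By the triangle inequality, $\delta_g(\zeta)=\delta(\zeta,g(\zeta))$ is $1$-Lipschitz for $\sigma$ near $\zeta_0$. If $\delta_0=1$, then $\delta_g\equiv1$.

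If $\delta_0<1$, there is a point $c\in\partial\Delta_0$ across which $g$ does not extend as a branch. For $\zeta$ near $\zeta_0$ we then have $\delta_g(\zeta)\le\sigma(\zeta,c)$. Indeed, a branch through $g(\zeta)$ on a disc containing $c$ would agree with $g$ on the intersection of this disc with $\Delta_0$, which is convex, and so it would extend $g$ across $c$. Thus $-\log\delta_g$ lies above the harmonic function $-\log\sigma(\cdot,c)$ near $\zeta_0$, with equality at $\zeta_0$. It therefore satisfies the sub-mean inequality on small circles about $\zeta_0$.

As $(\zeta_0,Y_0)$ is arbitrary, $-\log\delta$ is continuous and subharmonic on $\Gamma$. Since $\log W_n$ is harmonic on $\Gamma$, the function $W_n\delta^{-\alpha}$ is subharmonic.

\textbf{3.} \emph{The maximum principle.} The algebraic set $\{F^n(Y)=\gamma(\zeta)\}\subset\C\times\C^{k+1}$ is proper over $\C$, with finite fibres. Those of its components which are not contained in $\{Q_n=0\}$ meet $\{Q_n=0\}$ in finitely many points. Hence there is a finite set $S\subset\D$ such that $\Gamma$ is a finite covering over $\D\setminus S$. So $\Phi$ is bounded and subharmonic on $\D\setminus S$. Moreover $\delta(\zeta,Y)\ge\sigma(\zeta,S)$, where $\sigma(\zeta,\varnothing)=1$, and this lower bound tends to $1$ as $|\zeta|\to1$. Thus $\limsup_{|\zeta|\to1}\Phi(\zeta)$ is at most the right side of \eqref{e:schwarz}.

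Finite sets are removable for bounded subharmonic functions, so the maximum principle gives \eqref{e:schwarz} on $\D\setminus S$. The inequality extends to $S$ because $\Phi$ is lower semi-continuous. \qed

\subsection{Derivatives and H\"older norms}
For $y=[Y]\notin\Crit(f^n)$, put
\[
\kappa_n(y)=\|DF^n(Y)^{-1}\|\,\frac{\|F^n(Y)\|}{\|Y\|},\qquad
\kappa_n^*(y)=\max_{0\le i\le n}\kappa_i(f^{n-i}(y))\ge1 .
\]
These numbers do not depend on the lift $Y$, and
\begin{equation}\label{e:kappa}
\kappa_{n+m}\le\kappa_n\cdot(\kappa_m\circ f^n),\qquad\|Df^n(y)^{-1}\|\le\kappa_n(y).
\end{equation}
From now on fix $0<\theta\le\alpha/4$, and put
\[
B_n=\sup_z\sum_{f^n(y)=z}e^{S_nu(y)}\kappa_n(y)^\theta .
\]
Both $(M_n)$ and $(B_n)$ are submultiplicative.

\begin{prop}\label{p:LY}
For all $n\ge1$, $z\in\Pk$ and $h\in C^\theta$,
\begin{align}
&\sum_{f^n(y)=z}e^{S_nu(y)}\kappa_n^*(y)^\alpha\le CM_n,\label{e:max}\\
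&\|\cL^nh\|_\theta\le CM_n\|h\|_\theta,\label{e:equi}\\
&\|\cL^nh\|_\theta\le CB_n\|h\|_\theta+C_n\|h\|_\infty.\label{e:LY}
\end{align}
\end{prop}

\begin{proof}
\textbf{1.} Write $z=[Z]$ with $\|Z\|=1$. Let $g$ be a branch for the standard disc $Z+\zeta v$, defined for $|\zeta|<\delta(0,Y)$, with $g(0)=Y$. For $0\le i\le n$, the map $F^{n-i}\circ g$ takes values in $\Omega$. Cauchy's estimate gives
\[
\|DF^i(F^{n-i}(Y))^{-1}v\|\le R/\delta(0,Y).
\]
Let $2v$ run over an orthonormal basis. Then $\kappa_n^*([Y])$ is at most $C$ times the largest of the $k+1$ resulting numbers $1/\delta(0,Y)$. The Key Lemma now gives \eqref{e:max}. In particular $B_n\le CM_n$.

\textbf{2.} A point $z'$ near $z$ can be written as $[\gamma(r)]$, where $\gamma(\zeta)=Z+\zeta v$ is a standard disc with $v\perp Z$, and $r>0$ is comparable to $\dist(z,z')$. Put $s=r^{1/4}$, and let $\mathcal G$ be the set of all branches on $\{|\zeta|<s\}$. We compare the sums \eqref{e:lift} at $\gamma(0)$ and $\gamma(r)$.

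For $\zeta\in\{0,r\}$ we have $\Delta(\zeta,2s)\supset\{|\xi|<s\}$. So a point $(\zeta,Y)\in\Gamma$ which is not on a branch of $\mathcal G$ has $\delta(\zeta,Y)<2s$. By \eqref{e:schwarz} and \eqref{e:total}, these points contribute at most $Cs^\alpha M_n\|h\|_\infty$.

For $g\in\mathcal G$, write $W_n\circ g=|\phi_g|$ with $\phi_g$ holomorphic. By \eqref{e:total}, $\sum_g|\phi_g|\le CM_n$ on $\{|\zeta|<s\}$. Summing Cauchy's integral formula over $g$, we get
\[
\sum_{g\in\mathcal G}|\phi_g(r)-\phi_g(0)|\le CM_n\,r/s .
\]
Since $g$ takes values in $\Omega$, we also have
\[
\|g(r)-g(0)\|\le Cr/s,\qquad\|g(r)-g(0)\|\le Cr\kappa_n([g(0)])+C(r/s)^2 .
\]
Finally, the values of $\|Y\|^ah([Y])$ at two points $Y,Y'\in\Omega$ differ by at most $C\|h\|_\infty\|Y-Y'\|+C|h|_\theta\|Y-Y'\|^\theta$. As $\|\gamma(r)\|=1+O(r)$, these estimates give
\[
|\cL^nh(z)-\cL^nh(z')|\le CM_nr^{\alpha/4}\|h\|_\infty+C\big(B_nr^\theta+M_nr^{3\theta/2}\big)|h|_\theta .
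\]
This proves \eqref{e:equi}. For \eqref{e:LY}, use this bound when $M_nr^{\theta/2}\le B_n$, and use $\|\cL^nh\|_\infty\le M_n\|h\|_\infty$ for the remaining pairs of points.
\end{proof}

\section{Tree pressure}\label{s:tree}
Put $\lambda=\lim M_n^{1/n}=\inf M_n^{1/n}$. In this section we show that $\log\lambda=P(f,u)$. The upper bound for the pressure is a weighted form of Gromov's entropy estimate \cite{Gro03}. Let $\omega=dd^c\log\|Z\|$ be the Fubini--Study form, normalized by $\int\omega^k=1$.

\begin{lemm}\label{l:upper}
Let $\phi$ be a function on $\Pk$ of the form
\[
\phi([Z])=\Psi(Z)+A\log\big(\|Z\|/\|F(Z)\|\big),
\]
where $A>0$, $\Psi$ is plurisubharmonic and $e^\Psi$ is continuous. Then $P(f,\phi)\le\log\max\cL_\phi1$.
\end{lemm}

\begin{proof}
The function $G=\log\|F(Z)\|-d\log\|Z\|$ is smooth on $\Pk$, and $dd^cG=f^*\omega-d\,\omega$. We have $dd^c(\phi+AG)\ge-A(d-1)\omega$. So $\phi+AG$ is the decreasing limit of smooth functions $\psi_l$ satisfying the same inequality \cite{BK07}. Fix $l$ and $\eps>0$, and put $\varphi=\psi_l-(A+\eps)G$. Then
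\[
dd^c\varphi\ge(A+\eps)(\omega-f^*\omega)+\eps\omega .
\]
Write $\omega_j=(f^j)^*\omega$ and $\Theta_n=\sum_{j<n}\omega_j$. Summing along the orbit gives
\[
dd^ce^{S_n\varphi}\ge e^{S_n\varphi}\,dd^cS_n\varphi\ge e^{S_n\varphi}\big(\eps\Theta_n-(A+\eps)\omega_n\big).
\]
Wedge this with the closed positive form $\Theta_n^i\wedge\omega_n^{k-1-i}$ and integrate. The left side integrates to zero. Using this for $i=0,\dots,k-1$, we obtain
\[
\int e^{S_n\varphi}\,\Theta_n^k\le(1+A/\eps)^k\int e^{S_n\varphi}\,\omega_n^k
=(1+A/\eps)^k\int(\cL_\varphi^n1)\,\omega^k .
\]
The last integral is at most $(\max\cL_\varphi1)^n$.

By Lelong's inequality on the graph of $(\mathrm{id},f,\dots,f^{n-1})$, every Bowen ball of length $n$ and radius $\eta$ has $\Theta_n^k$-volume at least some $c(\eta)>0$ independent of $n$ \cite{Gro03}. Let $o(\eta)$ be the modulus of continuity of $\varphi$. For every $(n,2\eta)$-separated set $X$ it follows that
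\[
\sum_{x\in X}e^{S_n\varphi(x)}\le c(\eta)^{-1}e^{n\,o(\eta)}(1+A/\eps)^k(\max\cL_\varphi1)^n .
\]
By the variational principle, $P(f,\varphi)\le\log\max\cL_\varphi1$. Letting $\eps\to0$, we get $P(f,\phi)\le\log\max\cL_{\psi_l-AG}1$. Now let $l\to\infty$ and apply Dini's theorem.
\end{proof}

\begin{lemm}\label{l:lower}
If $K$ is a non-empty compact saturated set, then
\[
\limsup_{n\to\infty}\tfrac1n\log\max_K\cL^n1\le P(f|_K,u).
\]
\end{lemm}

\begin{proof}
We may assume that the left side is finite. Fix $\eta>0$, and put $u_\eta=\max\{u,\log(d^k\eta)\}$, a continuous function. The compact set $\{e^u\ge\eta\}$ avoids $\Crit(f)$. So there is $\eps>0$ such that each of its points is at distance more than $\eps$ from every other point with the same image.

We claim that each $z$ has an $(n,\eps)$-separated set $X_n(z)$ of admissible preimages of order $n$ with
\[
\sum_{x\in X_n(z)}e^{S_nu_\eta(x)}\ge\cL^n1(z).
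\]
Start with $X_0(z)=\{z\}$. To define $X_{n+1}(z)$, select all $y\in f^{-1}(z)$ with $e^{u(y)}\ge\eta$. Among those with $0<e^{u(y)}<\eta$, if there are any, select one which maximizes $\cL^n1(y)$. Let $X_{n+1}(z)$ be the union of the sets $X_n(y)$ over the selected points. The selected points are $\eps$-separated, and the last one has new weight $d^k\eta$, which compensates for those omitted. This proves the claim.

Choose $z_n\in K$ maximizing $\cL^n1$, and apply Misiurewicz's construction \cite[proof of Theorem 9.10]{Wal82} to the sets $X_n(z_n)$. It gives an invariant measure $\nu_\eta$ for which $h_{\nu_\eta}(f)+\int u_\eta\,d\nu_\eta$ is at least the left side of the lemma. This measure is a limit of averages along orbit segments in $K$, so $\nu_\eta(K)=1$. Take a weak limit as $\eta\to0$, and use (F4) and $u_\eta\downarrow u$.
\end{proof}

\begin{coro}\label{c:tree}
We have $P(f,u)=\log\lambda$. If $\nu$ is an $f^N$-invariant probability measure with $\int S_Nu\,d\nu>-\infty$, then $\log\kappa_N$ is $\nu$-integrable and
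\begin{equation}\label{e:exponent}
h_\nu(f^N)+\int S_Nu\,d\nu+\theta\int\log\kappa_N\,d\nu\le\log B_N .
\end{equation}
\end{coro}

\begin{proof}
Lemma \ref{l:upper}, applied to $f^N$ and $S_Nu$, gives $NP(f,u)\le\log M_N$. Lemma \ref{l:lower} with $K=\Pk$ gives $\log\lambda\le P(f,u)$.

On the unit sphere we have $c_N\le\kappa_N\le C_N/|Q_N|$, and $|Q_N|$ is bounded below by a constant times a power of $W_N$. This gives the integrability. By \eqref{e:alpha}, the function
\[
\Psi=\log(d^NW_N)-\theta\log|\det DF^N|+\theta\log\|\operatorname{adj}DF^N\|
\]
is plurisubharmonic, and $e^\Psi$ is continuous and vanishes where $W_N$ does. Apply Lemma \ref{l:upper} to $f^N$ with this $\Psi$ and $A=a-\theta$. The corresponding potential is $S_Nu+\theta\log\kappa_N$, and we get \eqref{e:exponent}.
\end{proof}

\section{The eigenfunction and the conformal measure}\label{s:conformal}
Put $\hL=\lambda^{-1}\cL$ and $w_n=\lambda^{-n}e^{S_nu}$.

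\begin{lemm}\label{l:rho}
There is $\rho\in C^\theta$ with $0\le\rho\le1$ and $\hL\rho=\rho$, which is positive outside $E$.
\end{lemm}

\begin{proof}
For $s>\lambda$, put $H_s=\sum_{n\ge0}s^{-n}\cL^n1$ and $A_s=\sum_{n\ge0}s^{-n}M_n$. Since $M_n\ge\lambda^n$, we have $A_s\to\infty$ as $s\downarrow\lambda$. By \eqref{e:equi}, the non-negative functions $\cL^n1/M_n$ are uniformly H\"older. They have maximum $1$, so their integrals against $\omega^k$ are bounded away from zero. Hence a subsequence of $H_s/A_s$ converges uniformly to a non-zero $\rho\in C^\theta$ with $0\le\rho\le1$. From $\cL H_s=s(H_s-1)$ we get $\hL\rho=\rho$.

The class of continuous non-negative functions with plurisubharmonic logarithm is stable under sums, non-zero locally uniform limits and push-forward by finite holomorphic maps. By \eqref{e:lift}, it contains $Z\mapsto\|Z\|^a\rho([Z])$. Thus $\log\rho$ is quasi-plurisubharmonic, and $\{\rho=0\}$ is $\mu_f$-null by (F1). This set is compact, and it is saturated because $\hL\rho=\rho$. By Proposition \ref{p:normal}, it is contained in $E$.
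\end{proof}

For the rest of this section and in the next one, we assume
\begin{equation}\tag{H}\label{H}
P(f|_{\Sigma_{\max}},u)<P(f,u).
\end{equation}
By Corollary \ref{c:sigma}, Lemma \ref{l:lower} and Corollary \ref{c:tree}, $\hL^n1\to0$ uniformly on $E$. So for each large $N$ the compact set $\{\hL^N1\ge1/2\}$ is disjoint from $E$, and therefore
\begin{equation}\label{e:drift}
\hL^N1\le\tfrac12+C_N\,\rho .
\end{equation}
Iteration gives $\hL^{jN}1\le2^{-j}+2C_N\rho$. Hence
\begin{equation}\label{e:bounded}
M_n\le C\lambda^n .
\end{equation}

\begin{prop}\label{p:conv}
Assume \eqref{H}. There is a finite positive measure $m$ with support $J$ such that $\hL^*m=m$, $m(\rho)=1$, and $\hL^nh\to m(h)\rho$ uniformly for every continuous $h$.
\end{prop}

\begin{proof}
By \eqref{e:equi} and \eqref{e:bounded}, $\hL$ is power bounded on $C^0$ and on $C^\theta$. So its orbits in $C^0$ are relatively compact. As in \cite{Lyu83}, we use Fact \ref{f:ap}, and determine the continuous eigenfunctions with eigenvalue of modulus one. They all vanish on $E$; in particular $E=\{\rho=0\}$.

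\textbf{1.} For $z\notin E$, let $m_z$ be a weak limit of the measures $\frac1n\sum_{j<n}(\hL^*)^j\delta_z$, and let $K_z$ be its support. Then $\hL^*m_z=m_z$, and $m_z(\varphi)=\varphi(z)$ whenever $\hL\varphi=\varphi$. Taking $\varphi=\rho$ shows that $K_z\not\subset E$.

The set $K_z$ is saturated. Indeed, let $y\notin\Lambda$ and $f(y)\in K_z$. If $h\ge0$ is continuous and $h(y)>0$, then $\hL h(f(y))>0$, so $m_z(h)=m_z(\hL h)>0$. By Proposition \ref{p:normal}, $K_z\supset J$. If $z\in J$, then $K_z=J$, because $J$ is totally invariant.

\textbf{2.} Let $\varphi$ be real and continuous with $\hL\varphi=\varphi$. Suppose that $\varphi/\rho$ is not constant on $K_z\setminus E$. Choose $c$ strictly between two of its values, and such that $\varphi-c\rho$ does not vanish identically on $J$. The positive and negative parts $\psi^\pm$ of $\varphi-c\rho$ satisfy $\psi^\pm\le\hL\psi^\pm$. Integration against $m_z$ shows that equality holds on $K_z$. Hence both compact sets $K_z\cap\{\psi^\pm=0\}$ are saturated. Neither is contained in $E$, so both contain $J$. This contradicts the choice of $c$.

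Thus $\varphi=c\rho$ on $K_z$ for some $c$. This constant is determined on $J$, so it does not depend on $z$. Then $\varphi(z)=m_z(\varphi)=c\rho(z)$ for all $z\notin E$, and $\varphi=c\rho$.

\textbf{3.} Let $\hL\varphi=\xi\varphi$ with $|\xi|=1$ and $\varphi\ne0$. The sequence $\hL^n|\varphi|$ is non-decreasing and relatively compact. By part 2 it converges to $c\rho$ for some $c>0$. Since $m_z(|\varphi|)=m_z(c\rho)$, we have $|\varphi|=c\rho$ on $J$. So equality holds on $J$ in the triangle inequality $|\hL\varphi|\le\hL|\varphi|$. This means that $\psi=\varphi/|\varphi|$ satisfies $\psi=\xi\,\psi\circ f$ on $J\setminus(E\cup\Lambda)$, a set of full $\mu_f$-measure. As $\mu_f$ is mixing, $\xi=1$.

By Fact \ref{f:ap}, $\hL^nh$ converges uniformly to a multiple of $\rho$. The measure $m=m_z/\rho(z)$, for any $z\in J\setminus E$, has the required properties.
\end{proof}

\section{Hyperbolicity and the spectral gap}\label{s:gap}

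\begin{prop}\label{p:contract}
Assume \eqref{H}. Then $\lim B_n^{1/n}<\lambda$.
\end{prop}

\begin{proof}
By submultiplicativity, it suffices to find $n$ with $B_n<\lambda^n$. By \eqref{e:max} and \eqref{e:bounded}, there is $C_0$ such that
\begin{equation}\label{e:C0}
\sum_{f^n(y)=z}w_n(y)\,\kappa_n^*(y)^{2\theta}\le C_0\qquad(n\ge0,\ z\in\Pk).
\end{equation}

\textbf{1.} \emph{A contracting segment.} The cocycle $DF(Y)\|Y\|/\|F(Y)\|$ is defined over $\Pk$ up to unimodular scalars. It expands the radial line by the factor $d$ and induces $Df$ on the quotient. By (F1), Oseledets' theorem applies to it over $\mu_f$. Its exponents are $\log d$ and those of $\mu_f$, and all are positive by (F3). We can therefore fix $x\in J\setminus E$ with $\kappa_j(x)\to0$.

Let $\eps>0$. Choose $j$ and a neighbourhood $U$ of $x$ on which $\kappa_j<\eps$ and $\rho>\rho(x)/2$. Let $\chi:\Pk\to[0,1]$ be continuous, equal to $1$ outside $U$ and to $0$ at $x$. Since $x$ is in the support of $m$, we have $m(\chi\rho)<1$. Pick $\eta>0$ and $\tau<1$ with $m(\chi(\rho+\eta))<\tau$. By Proposition \ref{p:conv}, there is $l\ge j$ such that
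\begin{equation}\label{e:avoid}
\hL^l\big(\chi(\rho+\eta)\big)\le\tau(\rho+\eta).
\end{equation}
Let $n=pl$ and $z\in\Pk$. For an admissible $y\in f^{-n}(z)$, write $y_i=f^{n-i}(y)$, so that $y_0=z$ and $y_n=y$. We split the sum $\sum_yw_n(y)\kappa_n(y)^\theta$ into two parts.

\textbf{2.} \emph{Orbits which miss $U$.} By \eqref{e:avoid}, the points $y$ with $y_l,y_{2l},\dots,y_{pl}\notin U$ have total $w_n$-weight at most $\tau^p(1+\eta)/\eta$. By \eqref{e:C0} and the Cauchy--Schwarz inequality, they contribute at most $(C_0\tau^p(1+\eta)/\eta)^{1/2}$.

\textbf{3.} \emph{Orbits which meet $U$.} For each remaining $y$, let $i$ be the first positive multiple of $l$ with $y_i\in U$. By \eqref{e:kappa},
\[
\kappa_n(y)\le\kappa_{n-i}(y)\cdot\eps\cdot\kappa_{i-j}(y_{i-j}).
\]
Group these points according to the pair $(i,y_i)$. A group consists of all admissible preimages of order $n-i$ of the point $y_i\in U$. Summing over one group, we have
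\[
\sum w_{n-i}(y)\kappa_{n-i}(y)^\theta\le C_0\le\frac{2C_0}{\rho(x)}\sum w_{n-i}(y),
\]
because $\hL^{n-i}1(y_i)\ge\rho(y_i)>\rho(x)/2$. Multiply by $\eps^\theta w_i(y_i)\kappa_{i-j}(y_{i-j})^\theta$, which is constant on the group, and use $\kappa_{i-j}(y_{i-j})\le\kappa_n^*(y)$. Adding over the groups, we find that their contribution is at most
\[
\frac{2C_0\eps^\theta}{\rho(x)}\sum_{f^n(y)=z}w_n(y)\kappa_n^*(y)^\theta\le\frac{2C_0^2\eps^\theta}{\rho(x)}.
\]

Both bounds are uniform in $z$. Choosing first $\eps$ small and then $p$ large, we get $B_n<\lambda^n$.
\end{proof}

\begin{coro}\label{c:gap}
Assume \eqref{H}. There is $\tau<1$ such that
\[
\|\hL^nh-m(h)\rho\|_\theta\le C\tau^n\|h\|_\theta\qquad(h\in C^\theta,\ n\ge0).
\]
\end{coro}

\begin{proof}
By \eqref{e:LY}, Proposition \ref{p:contract} and Fact \ref{f:hennion}, the essential spectral radius of $\hL$ on $C^\theta$ is less than $1$. By Proposition \ref{p:conv}, the restriction of $\hL$ to the invariant hyperplane $\{m(h)=0\}$ has no eigenvalue of modulus at least $1$. So this restriction has spectral radius less than $1$.
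\end{proof}

\section{Makarov and Smirnov's formalism for endomorphisms}\label{s:main}

\begin{prop}\label{p:unique}
Assume \eqref{H}. Then $\mu=\rho m$ is the unique equilibrium state of $u$. Its support is $J$, and its entropy and Lyapunov exponents are positive.
\end{prop}

\begin{proof}
Choose $N$ so large that \eqref{e:drift} holds and $B_N<2^{-\theta}\lambda^N$, and put $T=f^N$. Almost every $T$-ergodic component of an equilibrium state of $(f,u)$ is an equilibrium state of $(T,S_Nu)$. Since equilibrium states exist, the first assertion will follow if every ergodic equilibrium state $\nu$ of $(T,S_Nu)$ equals $\rho m$.

\textbf{1.} By \eqref{e:exponent},
\begin{equation}\label{e:expanding}
\int\log(2\kappa_N)\,d\nu<0 .
\end{equation}
By \eqref{e:kappa}, all Lyapunov exponents of $\nu$ are therefore positive. Taylor's formula gives $c>0$ such that
\[
\dist(x,x')\le\frac{c}{\kappa_N(x)}\quad\Longrightarrow\quad\dist(Tx,Tx')\ge\frac{\dist(x,x')}{2\kappa_N(x)} .
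\]
As $\log\kappa_N$ is integrable, Ma\~n\'e's lemma \cite[Lemma 2]{Man81} provides a countable partition of finite entropy whose element containing $x$ has diameter at most $c/\kappa_N(x)$, for almost every $x$. By \eqref{e:expanding} and Birkhoff's theorem, a typical point shares its forward itinerary with no other point. So this partition is a one-sided generator.

Let $\pi_z$ be the conditional probability of $\nu$ on the fibre $T^{-1}(z)$. Rokhlin's formula \cite{Rok67} now gives
\begin{equation}\label{e:rokhlin}
h_\nu(T)=-\int\sum_{T(y)=z}\pi_z(y)\log\pi_z(y)\,d\nu(z).
\end{equation}

\textbf{2.} For $\eta>0$, put $\psi=\rho+\eta$ and $\pi_z^\eta(y)=w_N(y)\psi(y)/\hL^N\psi(z)$. For almost every $z$ this is a probability on $T^{-1}(z)$. Let
\[
D_\eta(z)=\sum_y\pi_z(y)\log\frac{\pi_z(y)}{\pi^\eta_z(y)}\ge0
\]
be the relative entropy. By \eqref{e:rokhlin} and the invariance of $\nu$,
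\[
0=h_\nu(T)+\int\log w_N\,d\nu=\int\log\frac{\hL^N\psi}{\psi}\,d\nu-\int D_\eta\,d\nu .
\]
By \eqref{e:drift}, the ratio $\hL^N\psi/\psi$ is at most $1+C_N\eta$ everywhere, and at most $1/2$ on $E$. Therefore
\[
\nu(E)\log2+\int D_\eta\,d\nu\le C_N\eta .
\]
Let $\eta\to0$. We get $\nu(E)=0$ and, by Fatou's lemma, $\pi_z(y)=w_N(y)\rho(y)/\rho(z)$ for almost every $z$. Hence, for continuous $h$ and all $j$,
\[
\int h\,d\nu=\int\frac{\hL^{jN}(\rho h)}{\rho}\,d\nu .
\]
The integrand is bounded by $\|h\|_\infty$ and tends to $m(\rho h)$ outside $E$. So $\nu=\rho m$.

\textbf{3.} By (F1), proper algebraic sets are nowhere dense in $J$. So the support of $\rho m$ is $J$. For $z$ outside the proper algebraic set $T(E)\cup\bigcup_{j=1}^Nf^j(\Lambda)$, the probability $\pi_z$ found above charges $d^{kN}$ points. These $z$ form a set of positive measure, so the entropy is positive by \eqref{e:rokhlin}.
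\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
The potentials $u$ and $-tu$ have the same singular set, so we may assume $t=-1$. If \eqref{H} fails, then by (F4) the supremum defining $P(f|_{\Sigma_{\max}},u)$ is attained, and (1) holds. The two alternatives exclude each other, because $J$ is not contained in a proper algebraic set.

Assume \eqref{H}. Statement (a) follows from Corollaries \ref{c:tree} and \ref{c:gap}. Statement (b) follows from Proposition \ref{p:unique}, Corollary \ref{c:gap} and the identity
\[
\int(\varphi\circ f^n)\,\psi\,d\mu=m\big(\varphi\,\hL^n(\rho\psi)\big).
\]

It remains to prove analyticity. For complex $s$ near $1$, write
\[
\cL_{su}h=\cL_{u/2}\big(e^{(s-1/2)u}h\big).
\]
By Proposition \ref{p:LY} applied to $u/2$, the operator $\cL_{u/2}$ is bounded on $C^\theta$ for small $\theta$. The function $e^u$ is H\"older continuous, and $s\mapsto(x\mapsto x^{s-1/2})$ is holomorphic near $s=1$ with values in $C^{1/4}([0,\max e^u])$. So for small $\theta$ the operators $\cL_{su}$ form a holomorphic family on $C^\theta$.

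By analytic perturbation theory \cite[Chapter VII]{Kat76}, for $s$ near $1$ the operator $\cL_{su}$ has a simple dominant eigenvalue $\lambda(s)$ which is holomorphic in $s$. The corresponding spectral projection of the function $1$ is non-zero, as it is for $s=1$. Hence $\|\cL_{su}^n1\|_\infty^{1/n}\to|\lambda(s)|$. For real $s$, Corollary \ref{c:tree} applied to $su$ gives $P(f,su)=\log|\lambda(s)|$, which is real analytic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1} and Corollary \ref{c:generic}]
If $u$ is non-exceptional, then $\Sigma_{\max}$ is empty, and alternative (2) of Theorem \ref{t:2} holds for every $t<0$. This is Theorem \ref{t:1}. Together with Proposition \ref{p:generic}, it gives the corollary.
\end{proof}

\section{Exceptional maps revisited}\label{s:examples}
Let $f_1,\dots,f_k$ be polynomials of degree $d$ in one variable. Their product extends to an endomorphism $f$ of $\Pk$, for which the hyperplane at infinity is critical. So an invariant measure with $\int\log|\Jac f|\,d\nu>-\infty$ lives on the product of the filled Julia sets. There $\log|\Jac f|$ is cohomologous to $\sum_i\log|f_i'(z_i)|$. Hence, for $t<0$, the geometric pressure of $f$ is the sum of those of the $f_i$.

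First take $f_i(z)=z^2-6$ for all $i$. The product of the filled Julia sets lies in $[-3,3]^k$ and contains no postcritical point, so it avoids $E$. Alternative (2) therefore holds for every $t<0$. The Dirac mass at $(3,\dots,3)$ is the only invariant measure maximizing $\int\log|\Jac f|\,d\nu$. By (F4), the entropy of $\mu_t$ tends to $0$ as $t\to-\infty$. Thus our equilibrium states are not confined to the range of entropy above $(k-1)\log d$.

Next take $f(z,w)=(z^2-2,w^2)$. The two lines $z=\pm2$ form an exceptional set, and
\[
P(f,-t\log|\Jac f|)=\big(\max\{1-t,-2t\}+1-t\big)\log2 .
\]
There is a phase transition at $t=-1$, so the hypothesis of Theorem \ref{t:1} cannot be dropped. For $t\le-1$, normalized length on the circle $\{z=2,\ |w|=1\}$ is an equilibrium state. In contrast with dimension one, the phase beyond the transition has positive entropy.

In dimension one, the first alternative of Theorem \ref{t:2} is analysed by adding a coboundary with poles on $\Sigma_{\max}$, which makes the potential non-exceptional \cite{MS00,Zha15}. For $k\ge2$, we do not know whether the singularities required of such a coboundary can be described by finitely many equations. This leaves the following question.

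\begin{prob}
Let $f$ be an endomorphism of $\Pk$ and let $u\in\cU$ be exceptional. Is $P(f,-tu)$ the maximum of finitely many real analytic functions on $(-\infty,0)$?
\end{prob}

\appendix
\section{Two spectral theorems}
Let $A$ be a bounded operator on a complex Banach space.

\begin{fact}[Jacobs, de Leeuw and Glicksberg; see \cite{Lyu83}]\label{f:ap}
Suppose that every orbit of $A$ is relatively compact. Then the space is the direct sum of $\{h:A^nh\to0\}$ and the closed span of the eigenvectors with eigenvalues of modulus one.
\end{fact}

\begin{fact}[Hennion \cite{Hen93}]\label{f:hennion}
Suppose that the unit ball is totally bounded for a weaker norm $|\cdot|$, and that $\|A^nh\|\le r_n\|h\|+R_n|h|$ for all $n$ and $h$. Then the essential spectral radius of $A$ is at most $\liminf r_n^{1/n}$.
\end{fact}

\end{document}
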